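\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\pa}{\partial}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\End}{\operatorname{End}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Legendrian Spheres in Closed Contact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every closed contact manifold of dimension at least five, every formal isotopy class of Legendrian spheres contains infinitely many Legendrian isotopy classes. No fillability is assumed. The contact manifold may be overtwisted, and the spheres still have tight complements. They are distinguished by the homology of Lagrangian fillings of their belt spheres in Liouville cobordisms with hypertight negative end.
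\end{abstract}

\maketitle

\section{Introduction}

Let $(Y,\xi)$ be a cooriented contact manifold of dimension $2n+1$. An embedding of an $n$-manifold into $Y$ is \emph{Legendrian} if it is tangent to $\xi$. A \emph{formal Legendrian embedding} is a smooth embedding together with a homotopy of its differential, through monomorphisms, to one whose images are Lagrangian subspaces of $\xi$. The formal isotopy class of a Legendrian embedding records its classical invariants. For $n>1$, Murphy \cite{Mu} showed that each formal class of a closed connected manifold contains exactly one Legendrian isotopy class of \emph{loose} embeddings. We are concerned with the others: \emph{How many Legendrian isotopy classes of spheres does a formal class contain?}

For $n=1$ and the standard $3$-sphere, the number is finite \cite{CGH}, and it is at most one for the unknot \cite{EF}.

For $n>1$, Ekholm, Etnyre and Sullivan \cite[Theorem 1.1]{EES} found infinitely many non-isotopic Legendrian spheres in standard contact $\R^{2n+1}$ with the same classical invariants. Further infinite families are known in the standard sphere \cite{EGL,La2,LS} and in contactizations \cite{St}. Lazarev \cite{La1} found them in boundaries of flexible Weinstein domains, for formal classes which have a formal Lagrangian filling and satisfy some topological conditions. In all of these results the ambient manifold is a contactization or has a Liouville filling, which is what makes the holomorphic curve invariants available. A general contact manifold has no filling, and the contact homology of an overtwisted one vanishes. We show that no hypothesis on the contact structure or on the formal class is needed.

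\begin{thm}\label{main}
Let $(Y,\xi)$ be any closed connected cooriented contact manifold of dimension $2n+1$, with $n>1$. Every formal isotopy class of Legendrian embeddings $S^n\to Y$ contains an infinite family of Legendrian embeddings such that no contactomorphism of $Y$ takes the image of one to the image of another. In particular they are pairwise not Legendrian isotopic. All of them are non-loose and have tight complements.
\end{thm}

For $Y=S^{2n+1}$ this contains the theorem of \cite{EES}. The statement is false for $n=1$, and it is false for some open manifolds (Remark \ref{open}). We do not know whether the sphere can be replaced by an arbitrary closed manifold (Remark \ref{nonsphere}).

To distinguish spheres $K\subset Y$ we perform Legendrian surgery on $K$ and study exact Lagrangian fillings $L$ of the belt sphere. We allow $L$ to lie in any Liouville cobordism whose negative end has no contractible Reeb orbits. The invariant $b(K)$ is the smallest positive value of $\dim\widetilde H^*(L;\Z_2)$. The proof has two halves. First, for certain satellites $P_N(K)$ we show that the Floer algebra of a small filling would surject onto an $N\times N$ matrix algebra, and deduce that $b(P_N(K))\ge N-1$. Second, we show that every formal class in every $Y$ contains a sphere $K$ for which all $b(P_N(K))$ are finite.

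Several ideas come from earlier work. The satellites $P_N$ are Lazarev's \cite{La2}, who distinguished them in the standard sphere. The passage from overtwisted to arbitrary manifolds uses the cobordisms of Casals, Murphy and Presas \cite{CMP} in the manner of \cite{La3}. Our use of bordism theory follows Bowden, Crowley and Stipsicz \cite{BCS}. Performing Weinstein surgeries on a manifold with good Reeb dynamics is the strategy of \cite{BGMZ}. Hypertight ends are used in place of fillings in \cite{AFM,CO}.

\part{Legendrian Spheres and their Fillings}

\section{An invariant of Legendrian spheres}

In this section we fix notation for surgery and define the invariant $b$. Its main property, Proposition \ref{gap}, requires Floer theory and is proved in Part 2.

Throughout, $n>1$. Contactomorphisms preserve coorientations, Legendrian spheres are parameterized, and cohomology has $\Z_2$ coefficients. A link is \emph{loose} if each component is loose in the complement of the others. An \emph{exact filling} of a Legendrian is an embedded Lagrangian, cylindrical over the Legendrian at infinity, on which the Liouville form has a primitive vanishing at infinity.

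\subsection{Surgery and meridians}\label{surgery}
For a Legendrian sphere $K\subset Y$, let $Y_K$ be the result of Legendrian surgery on $K$, and let $\beta_K\subset Y_K$ be the belt sphere. Contact $(+1)$-surgery on $\beta_K$ gives back $Y$. Conversely, $(+1)$-surgery on any sphere $\beta$ produces a \emph{dual sphere}, and Legendrian surgery on the dual sphere restores the original manifold with belt sphere $\beta$.

In a neighborhood $T^*S^n\times\R$ of the sphere, the two kinds of surgery amount to cutting along $T^*S^n\times\{0\}$ and regluing by the Dehn twist $\tau$ or by its inverse \cite{Av}. The standard sphere is the open book $(T^*S^n,\tau)$, and the zero section of a page is the standard unknot. Thus $(+1)$-surgery on a standard unknot has the effect of attaching a trivial Weinstein handle of index $n$. The open book $(T^*S^n,\tau^{-1})$ is overtwisted \cite[Theorem 1.1]{CMP}.

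We write
\begin{equation}\label{jet}
J^1S^n=\{(q,y)\in S^n\times\R^{n+1}\},\qquad \alpha=q\cdot dy,\qquad \Lambda_y=S^n\times\{y\}.
\end{equation}
Every Legendrian sphere has a neighborhood of this form, in which it equals $\Lambda_0$. For a belt sphere, the $\Lambda_y$ are the boundaries of the parallel co-cores of the handle.

A \emph{saucer} is the standard unknot with its rotationally symmetric front, which has an upper sheet, a lower sheet and one cusp edge. Suppose that a Legendrian $A$ is a horizontal sheet in some chart. Place a small saucer just above or just below $A$, and push the center of its adjacent sheet through $A$. The result is a \emph{meridian} of $A$. It bounds a \emph{linking disk}, a Lagrangian disk in the symplectization which meets the cylinder over $A$ transversely in one point. A co-core which is slid out of its handle becomes a linking disk of the attaching sphere \cite{GPS2}. Hence meridians at $N$ distinct points of $K$ form a link which is isotopic in $Y_K$ to a link $\Lambda_{y_1}\cup\dots\cup\Lambda_{y_N}$ near $\beta_K$.

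By a \emph{connected sum} we mean the cusp connected sum along a framed isotropic arc \cite[Section 4.2]{EES}, \cite{DR}. There is an exact Lagrangian cobordism, with a single $1$-handle, from a link up to such a sum. The sum with a split standard unknot can be formed with either orientation, and it does not change the isotopy class.

\begin{dfn}
An \emph{$N$-pattern} is a Legendrian sphere in $J^1S^n$ obtained from $N$ distinct spheres $\Lambda_{y_1},\dots,\Lambda_{y_N}$ by $N-1$ connected sums. An $N$-pattern \emph{near} a Legendrian sphere is an $N$-pattern in its neighborhood \eqref{jet}.
\end{dfn}

By a Legendrian isotopy we may move $(y_1,\dots,y_N)$ to any configuration of distinct points, dragging the arcs along. By rescaling $y$ we may make a pattern arbitrarily thin.

\subsection{Hypertight fillings}
A closed contact manifold is \emph{hypertight} if it has a contact form with no contractible Reeb orbit. The form may be degenerate. A \emph{hypertight filling} of $M$ is a Liouville cobordism $W$ with $\pa_+W=M$ such that $\pa_-W$ is hypertight or empty. Lagrangian fillings in $W$ are always disjoint from $\pa_-W$.

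\begin{prop}\label{gap}
Let $\beta\subset M$ be an $N$-pattern near some Legendrian sphere. Let $L$ be a connected exact filling of $\beta$ in a hypertight filling of $M$. Then $\dim\widetilde H^*(L)$ is either $0$ or at least $N-1$.
\end{prop}

\begin{dfn}
For a Legendrian sphere $K$ in a closed contact manifold $Y$, let $b(K)$ be the smallest positive value of $\dim\widetilde H^*(L)$, where $L$ ranges over the connected exact fillings of $\beta_K$ in all hypertight fillings of $Y_K$. If there is no such value, put $b(K)=\infty$.
\end{dfn}

\begin{lem}\label{invariance}
The number $b(K)$ is unchanged by contactomorphisms of $Y$. It takes finitely many values as $K$ ranges over the parameterizations of a fixed Legendrian submanifold.
\end{lem}

\begin{proof}
The number $b(K)$ depends only on the pair $(Y_K,\beta_K)$, which gives the first claim. If two parameterizations differ by a diffeomorphism which extends over $D^{n+1}$, then the cotangent lift of an extension identifies the two handles together with their co-cores. The group of diffeomorphisms of $S^n$ modulo those which extend over $D^{n+1}$ is finite \cite{Ce,KM}.
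\end{proof}

\section{Cobordisms from hypertight manifolds}

In this section we show how to put a hypertight manifold underneath a prescribed almost contact manifold.

\subsection{Removing contractible orbits}
The following construction is an iterated spinal open book; compare \cite{Av,LVW}.

\begin{lem}\label{hyper}
Let $M$ be a closed contact manifold of any odd dimension. There are a Liouville cobordism $C$ from $M$ to a contact manifold $M'$, a retraction $r\colon C\to M$, and a map $g\colon C\to T^k$ to a torus which is constant on $M$, with the following properties.
\begin{enumerate}
\item The identity of $TC|_M$ extends to a stable isomorphism of complex vector bundles $TC\cong r^*(TC|_M)$.
\item For some contact form on $M'$, the map $g$ takes every closed Reeb orbit to a non-zero class in $H_1(T^k;\Z)$.
\end{enumerate}
In particular $M'$ is hypertight.
\end{lem}

\begin{proof}
We use induction on the dimension and treat the components of $M$ separately. If $M$ is a circle, let $C$ be a pair of pants with two positive boundary components. Then $C\simeq M\vee S^1$, and we let $r$ and $g$ be the two collapsing maps.

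In higher dimensions, $M$ is supported by an open book whose page $P$ is a Liouville domain and whose monodromy $\phi$ is supported in the interior of $P$ \cite{Gi}. Let $\Gamma=\pa P$, and let $C_\Gamma,\Gamma',r_\Gamma,g_\Gamma$ and a contact form $\alpha'$ on $\Gamma'$ be given by induction. Put $P'=P\cup C_\Gamma$. Extend $\phi$ by the identity over $C_\Gamma$. Extend $r_\Gamma$ by the identity and $g_\Gamma$ by a constant over $P$.

Let $A=[-1,1]\times S^1$, with coordinates $(s,\theta)$, and let $D$ be a small disk in its interior. Choose a primitive $\lambda_A$ of $ds\wedge d\theta$ which equals $s\,d\theta$ near $\pa A$ and is the radial form near $D$. Pull back the mapping torus $P'_\phi\to\pa D$ by a retraction $A\setminus\operatorname{int}D\to\pa D$. This gives a bundle $E$ over $A\setminus\operatorname{int}D$. The usual $1$-form on the mapping torus pulls back to a form $\lambda_E$. This form is a Liouville form on each fiber, and it equals the form of $P'$ on the trivial subbundle whose fiber is the complement of $\operatorname{supp}\phi$. Set
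\[
C=E\cup(C_\Gamma\times D),\qquad \lambda=\lambda_E+c\,\lambda_A .
\]
For large $c$, the form $d\lambda$ is symplectic and the Liouville field is transverse to all faces of $C$. It points out along $\Gamma'\times A$ and $E|_{\pa A}$. It points in along $\Gamma\times D$ and $P_\phi$. The corners lie in the region where $\lambda$ is a product, and we round them there. The negative boundary $P_\phi\cup(\Gamma\times D)$ is the contact manifold defined by the open book, which is $M$.

Define $r$ on $C_\Gamma\times D$ as $r_\Gamma\times\operatorname{id}$. On $E$, define it as the bundle map to $P'_\phi$ followed by $r_\Gamma$ in each fiber. As a complex bundle, $TC$ is the sum of the vertical tangent bundle and the trivial bundle $TA$. So (1) follows from (1) for $C_\Gamma$. Let $g$ have two components. The first is $g_\Gamma$ on each fiber. The second is the projection to $A$ followed by a map $A\to S^1$ which is homotopic to $\theta$ and constant on $D$.

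It remains to check (2). Write the collar of $\Gamma'$ as $(1-\delta,1]\times\Gamma'$, with form $\varrho\,\alpha'$, and round the positive corners along curves in the $(\varrho,s)$-plane. Over this collar the Reeb field is $a_1R_{\alpha'}+a_2\pa_\theta$, where $a_1$ and $a_2$ are constant along orbits. If $a_2\ne0$, a closed orbit is detected by the second component of $g$. If $a_2=0$, it is a Reeb orbit of $\alpha'$ and is detected by the first. All other orbits lie in $E|_{\pa A}$ and are transverse to the fibers. They wind around $A$ and are detected by the second component.
\end{proof}

\begin{cor}\label{below}
Let $Y$ be a closed connected contact manifold of dimension $2n+1$. There is a stably complex cobordism from a hypertight manifold $Y^h$ to $Y$ which induces the stable complex structures of the contact structures on both ends, and which is built on $Y^h$ from handles of index at most $n+1$.
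\end{cor}

\begin{proof}
Apply Lemma \ref{hyper} to $Y$, put $Y^h=M'$, and turn $C$ upside down. By (1), its stable complex structure is pulled back from $Y$ by $r$. Surgery below the middle dimension in the interior of $C$ preserves this property and makes $r$ an $(n+1)$-connected map \cite[Proposition 4]{Kr}, \cite[Section 2.1]{BCS}. Since $r$ is a retraction, the pair $(C,Y)$ is then $n$-connected. As $n\le\dim C-4$, Wall's theorem \cite{Wa} gives a handle decomposition of $C$ on $Y$ with handles of index at least $n+1$. The dual decomposition is the one required.
\end{proof}

\subsection{Formal cobordisms of pairs}
Let $(M_0,\Lambda)$ and $(M_1,\Lambda)$ be closed contact $(2n+1)$-manifolds, each with a Legendrian sphere. A \emph{formal cobordism} $(M_0,\Lambda)\to(M_1,\Lambda)$ is a stably complex cobordism, compatible with the contact structures on the ends, which is a product over a neighborhood of $\Lambda$ and is built on $M_0$ from handles of index at most $n+1$ attached outside that neighborhood. Weinstein handles attached away from $\Lambda$ give examples. Formal cobordisms can be composed. One which has only handles of index $n+1$ can also be reversed.

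\begin{lem}\label{realize}
Suppose there is a formal cobordism $(M_0,\Lambda)\to(M_1,\Lambda)$, with $M_1$ connected. Then $M_1$ has a contact structure $\xi'$ with the following properties.
\begin{enumerate}
\item It agrees with the given structure near $\Lambda$, and is homotopic to it as an almost contact structure relative to a neighborhood of $\Lambda$.
\item It is obtained from the disjoint union of $M_0$ and a Stein fillable sphere by a sequence of surgeries in the complement of $\Lambda$. Each surgery is either subcritical or along a sphere which is loose in that complement.
\end{enumerate}
\end{lem}

\begin{proof}
The map $SO(2n+2)/U(n+1)\to SO/U$ is $(2n+1)$-connected. So the stable complex structure on the cobordism comes from an almost complex structure which extends the given one over $M_0$ and over the product region. Apply Eliashberg's existence theorem, in its flexible form \cite[Chapter 13]{CE}, to one handle at a time in the complement of $\Lambda$.

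The resulting contact structure on $M_1$ is stably homotopic to the given one, relative to a neighborhood of $\Lambda$. By the same connectivity, the two differ by connected sum with a stably trivial almost contact structure on $S^{2n+1}$. Such a structure bounds the disk as a stably complex manifold, so it is represented by a Stein fillable contact structure \cite[Theorem 1.2]{BCS}. Take the connected sum with this sphere.
\end{proof}

\section{Examples and constructions}

In Section \ref{satellites} we construct the satellites $P_N$, and in Section \ref{fillpatterns} we construct fillings of patterns. Section \ref{goodspheres} produces a suitable companion in every formal class. Theorem \ref{main} is proved in Section \ref{proofmain}.

\subsection{Satellites}\label{satellites}
The results of this subsection are local versions of \cite[Theorem 1.21]{La2}, which is stated for Weinstein domains. We include proofs, since we need them in manifolds without fillings.

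\begin{lem}\label{link}
Let $A_1\cup\dots\cup A_k$ be a Legendrian link of spheres in a connected contact manifold $M$, and let $N_1,\dots,N_k\ge1$. After a Legendrian isotopy of the link, there is a standard unknot $U\subset M$ disjoint from it with the following properties.
\begin{enumerate}
\item $U$ is a connected sum of meridians, $N_j$ of them around $A_j$, with any prescribed orientations.
\item The link is loose in the $(+1)$-surgery of $M$ along $U$.
\end{enumerate}
\end{lem}

\begin{proof}
In a Darboux ball disjoint from the link, take $\sum_jN_j$ disjoint pairs of saucers $m_i,\mu_i$, where the lower sheet of $m_i$ dips through the upper sheet of $\mu_i$. Each saucer of a pair is a meridian of the other. Let $U$ be a connected sum of all the $\mu_i$. Replace $A_j$ by its connected sum with $N_j$ of the $m_i$, attached at the tops of their upper sheets with the prescribed orientations. This does not change the isotopy class of the link in $M$, and (1) holds.

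For (2), fix one saucer $m=m_i$. Shrink it into a thin neighborhood of $U$ which meets the link only in $m$ and in the tube attached to its top. Identify this neighborhood with part of $T^*S^n\times\R$, so that $m$ is rotationally symmetric about a pole of $S^n$. Let $s$ be the distance from the pole and $p$ the dual coordinate. Near its center the lower sheet of $m$ is $z=s^2-\delta$, so $p=2s$ there.

Perform the surgery with a Dehn twist supported in $|p|\le\eta$, where $\eta\ll\delta$. Then raise the lower sheet to $z=s^2+\delta$. This is a Legendrian isotopy in the surgered manifold. Afterwards the saucer lies in $\{z>0\}$, and the part of its lower sheet with $|p|\le\eta$ has been replaced by its image under $\tau^{\pm1}$. The profile of the image is the curve
\[
s=\tfrac12p\pm\gamma(p),\qquad p\ge0,
\]
where $\gamma$ is a convex function which decreases from $\gamma(0)=\pi$ and vanishes for $p\ge\eta$. The two signs correspond to the two kinds of surgery.

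With the sign $+$, the profile of the front starts over the opposite pole $s=\pi$ and runs in to a cusp at a positive value of $s$. It then runs out along the lower sheet to the cusp edge of the saucer, and returns along the upper sheet. This is a zigzag. Its product with the sphere $S^{n-1}$ of directions is a loose chart \cite[Section 2.1]{CMP}, and the chart is disjoint from the rest of the link.

The sign $+$ cannot belong to Legendrian surgery. Indeed, after Legendrian surgery on the unknot in $S^{2n+1}$ a meridian bounds a cotangent fiber of $T^*S^{n+1}$, so it is not loose. Hence the sign $+$ belongs to $(+1)$-surgery. Since every $A_j$ contains some $m_i$, this proves (2).
\end{proof}

For Legendrian spheres $P\subset J^1S^n$ and $K\subset Y$, let $P(K)$ be the image of $P$ in a standard neighborhood of $K$.

\begin{prop}\label{satellite}
For each odd $N$ there is a Legendrian sphere $P_N\subset J^1S^n$ with the following properties.
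\begin{enumerate}
\item For every $K\subset Y$, there is a contactomorphism $Y_{P_N(K)}\cong Y_K$ which takes the belt sphere to an $N$-pattern near $\beta_K$.
\item The operation $K\mapsto P_N(K)$ induces a bijection on formal isotopy classes of spheres in $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{link} to the zero section $A\subset M=J^1S^n$, using $N$ meridians whose signs add up to $1$. In $M_A$ the sphere $U$ is a connected sum of $N$ spheres $\Lambda_{y_i}$ near $\beta_A$. The arcs are subcritical and $M_A$ is simply connected, so by the $h$-principle they can be moved into the neighborhood of $\beta_A$. Thus $U\subset M_A$ is an $N$-pattern.

Let $M_-$ be the $(+1)$-surgery of $M_A$ along $U$, and let $P_N\subset M_-$ be the dual sphere. Performing the two surgeries in the opposite order, we obtain $M_-$ from $M$ by attaching a trivial $n$-handle and then an $(n+1)$-handle along $A$. The sphere $A$ is loose, and its algebraic intersection number with the belt sphere of the $n$-handle is $\pm1$. By the Whitney trick and the $h$-principle for loose Legendrians, the two handles cancel \cite[Chapter 14]{CE}. So there is a contactomorphism $M_-\cong M$ which is the identity outside a compact set. We regard $P_N$ as a sphere in $M$, and (1) follows.

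The $n$-handle adds a summand $\Z$ to $H_n(M;\Z)$, generated by $[P_N]$. Let $a$ be the generator of $H_n(M;\Z)$. The second handle kills $[A]=a\pm[P_N]$. So, after reparameterizing by a reflection if necessary, $P_N$ is homotopic to the zero section. It is therefore smoothly isotopic to the zero section \cite{Hae}.

Formal Legendrian structures on a fixed embedded sphere are the sections of a bundle over $S^n$. Its fiber $F$ is the homotopy fiber of the map from $U(n)$ to the Stiefel manifold $V_{2n+1,n}$, and $F$ is connected. Hence, up to homotopy, any two sections differ by an element of $\pi_n(F)$ supported in a small disk. It follows that $P_N(K)$ is formally isotopic to $K$ modified in a small disk by a fixed element $c_N\in\pi_n(F)$. Modification by $c_N^{-1}$ is the inverse operation, which gives (2).
\end{proof}

\subsection{Fillings of patterns}\label{fillpatterns}

\begin{dfn}
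A Legendrian sphere $\beta\subset M$ is \emph{good} if, in some hypertight filling of $M$, it has an exact filling which is obtained from a ball by attaching one $1$-handle and one $n$-handle along disjoint regions.
\end{dfn}

Attaching Weinstein handles to $M$ away from $\beta$ preserves this property.

\begin{lem}\label{fill}
Let $\beta\subset M$ be good and let $N\ge2$. Then every $N$-pattern near $\beta$ has a connected exact filling $L$, in a hypertight filling of $M$, with $H^1(L)\ne0$.
\end{lem}

\begin{proof}
Let $L_1$ be the filling in the definition, with its cylindrical end. Put $x=rq$, where $r$ is the radial coordinate of the symplectization. The symplectization of \eqref{jet} is then $\{(x,y):x\neq0\}$ with Liouville form $x\cdot dy$. The end of $L_1$ is $\{y=0,\ |x|\ge1\}$. Extend these coordinates to a Weinstein neighborhood of $L_1$. The cylinder over $\Lambda_y$ is the graph of the differential of the linear function $x\mapsto x\cdot y$.

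The compact part of $L_1$ is $D^n\times[-1,0]$ with the two handles attached disjointly to $D^n\times\{0\}$. By the disk theorem we may identify its boundary with the boundary of a box in $x$-space, matching the bottom and the sides. Hence there is a Morse function $f$ on $L_1$ which equals $x_1$ at infinity and has exactly two critical points, of indices $1$ and $n$, both on the level $f=0$.

Near each critical point, $f$ is an indefinite quadratic form $Q$ in Morse coordinates. Choose $v\ne0$ with $Q(v)=0$, and put $\ell=Q(v,\cdot)$. Cut off $\ell$ outside small neighborhoods of the two critical points. For small $\eta>0$ and $\delta>0$ set
\[
f_i=\delta\,(i f+\eta\, i^2\ell),\qquad i=1,\dots,N.
\]
Near each critical point of $f$, the function $f_i-f_j$ has a single critical point, located at $-\frac12\eta(i+j)v$. It has no others. The critical value is $0$, and $df_i=-\delta\eta\,ij\,\ell$ there. The numbers $i+j$ and $ij$ determine $\{i,j\}$. So the union of the graphs of the $df_i$ is an immersed filling of $\bigcup_i\Lambda_{i\delta e_1}$ with only transverse double points. The primitive of the Liouville form which vanishes at infinity takes the same value on both branches at each double point, because the critical values are $0$.

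Resolve the double points by Lagrangian surgery \cite{Po}. In a chart where the branches are $\R^{n+1}$ and $i\R^{n+1}$, replace them by $\{\gamma(t)u:u\in S^n\}$. Here $\gamma\subset\C$ is an embedded curve in the half-plane $\{\Re z+\operatorname{Im}z>0\}$ which agrees with the positive real and imaginary half-axes at its ends. We can choose $\gamma$ with $\int_\gamma|z|^2\,d\arg z=0$: let the argument first decrease slightly at a large radius, and then increase to $\pi/2$ at a small radius. With this choice the primitive extends over the surgery. We obtain a connected exact filling of the link.

Finally attach the $N-1$ one-handles which produce the pattern. They are attached to a connected manifold, so $H^1(L)\neq0$.
\end{proof}

\subsection{Good belt spheres}\label{goodspheres}
We start with a single example and then spread it by $h$-principles.

\begin{lem}\label{seed}
The standard sphere $S=S^{2n+1}$ contains a good Legendrian sphere $\beta'$ whose $(+1)$-surgery $S^-$ is overtwisted.
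\end{lem}

\begin{proof}
Let $\beta_1,\beta_2\subset S$ be the zero sections of two nearby pages of $(T^*S^n,\tau)$. The result of $(+1)$-surgery on both is the overtwisted open book $M=(T^*S^n,\tau^{-1})$. Apply Lemma \ref{link} to the two dual spheres in $M$, with $N_1=N_2=1$. In $S$, the sphere $U$ is a connected sum $\beta'$ of $\beta_1$ and $\beta_2$.

The $(+1)$-surgery of $S$ along $\beta'$ is obtained from $M$ by a subcritical surgery followed by surgery along a loose link. Such surgeries preserve overtwistedness, because their attaching spheres can be moved off an overtwisted disk \cite[Section 2.3]{CMP}.

The sphere $\beta_2$ is a Reeb push-off of $\beta_1$. The symplectization of a neighborhood of $\beta_1$ is $T^*S^n\times\{(r,z):r>0\}$. It contains the product of the zero section with a U-shaped arc whose two ends are the rays corresponding to $\beta_1$ and $\beta_2$. By widening the bottom of the U we can arrange that $\int r\,dz=0$ along the arc. This gives an exact filling $S^n\times[0,1]$ of $\beta_1\cup\beta_2$ in the ball. It is a ball with one $n$-handle, and the connected sum adds a disjoint $1$-handle. So $\beta'$ is good.
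\end{proof}

\begin{prop}\label{good}
Let $(Y,\xi)$ be closed and connected. Every formal isotopy class of spheres in $Y$ contains a Legendrian $K$ such that $\beta_K\subset Y_K$ is good.
\end{prop}

\begin{proof}
\emph{First suppose that $\xi$ is overtwisted.} Let $K_0$ be any Legendrian sphere in the given class. Let $Y^h$ be as in Corollary \ref{below}, and write $O$ for a standard unknot. There are formal cobordisms
\begin{multline*}
(Y^h\sqcup S,\beta')\to(Y\sqcup S,\beta')\to(Y\#S,\beta')\to(Y\#S^-,O)\\
\to(Y\#S,O)=(Y,O)\to(Y_{K_0},\beta_{K_0}).
\end{multline*}
The first comes from Corollary \ref{below}, and the second is a $1$-handle. For the third, attach a Weinstein handle to $S^-$ along the dual sphere of $\beta'$, and place $O$ as a meridian of that sphere. This gives a formal cobordism $(S^-,O)\to(S,\beta')$, which we reverse. The fourth is the same handle, with $O$ placed in a ball disjoint from the attaching sphere. The last is the handle along $K_0$, with $O$ placed as a meridian of $K_0$.

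Apply Lemma \ref{realize} to the composition. We obtain a contact structure $\xi'$ on $Y_{K_0}$. The sphere $\beta_{K_0}$ is good for $\xi'$, since $\beta'$ is good in $Y^h\sqcup S$ and all the surgeries avoid it.

Now perform $(+1)$-surgery on $\beta_{K_0}$ in $(Y_{K_0},\xi')$. By Lemma \ref{realize}(1), the result is a contact structure $\xi_1$ on $Y$ which equals $\xi$ near $K_0$ and is homotopic to $\xi$ relative to a neighborhood of $K_0$. By Lemma \ref{realize}(2), $(Y,\xi_1)$ is obtained by subcritical and loose surgeries from a manifold which has $S^-$ as a component. So $\xi_1$ is overtwisted.

By the parametric $h$-principle \cite[Theorem 1.2]{BEM}, the path of almost contact structures from $\xi_1$ to $\xi$ is homotopic, with fixed ends, to a path of contact structures. Gray's theorem gives an isotopy $\psi_t$ with $(\psi_1)_*\xi_1=\xi$. Put $K=\psi_1\circ K_0$. Then $\beta_K$ is good. A path of almost contact structures transports formal classes in a way that depends only on its homotopy class. The original path takes the class of $K_0$ to itself, and the path of contact structures takes it to the class of $K$. So $K$ is formally isotopic to $K_0$.

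\emph{Now let $\xi$ be arbitrary.} There is a Weinstein cobordism $C$, diffeomorphic to $Y\times[0,1]$, from an overtwisted structure $\xi_{\ot}$ to $\xi$ \cite[Section 8]{CMP}; see also \cite[Section 1.2]{La3}. The almost contact structures on the slices $Y\times\{t\}$ give a bijection between formal classes in $(Y,\xi_{\ot})$ and in $(Y,\xi)$. In the class corresponding to the given one, choose $K^-\subset(Y,\xi_{\ot})$ with good belt sphere.

After a small perturbation, $K^-$ misses the stable manifolds of $C$, which meet $\pa_-C$ in dimension at most $n$. The Liouville flow then carries $K^-$ along an embedded Lagrangian cylinder to a sphere $K\subset(Y,\xi)$. The cylinder has codimension $n+1\ge3$. By Hudson's theorem \cite{Hu}, an ambient isotopy fixed on $\pa_-C$ takes it to $K^-\times[0,1]$. After this isotopy the sphere $K^-$ is Legendrian for the almost contact structure on every slice. Hence $K$ lies in the given formal class.

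Finally, attach the handle along $K^-$ before the handles of $C$. This shows that $(Y_K,\beta_K)$ is obtained from the surgery on $K^-$ by attaching Weinstein handles away from the belt sphere. So $\beta_K$ is good.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
Fix a formal class, and let $N\ge3$ be odd. By Propositions \ref{satellite}(2) and \ref{good}, there is a sphere $K'_N$ with good belt sphere such that $K_N=P_N(K'_N)$ lies in the given class. By Proposition \ref{satellite}(1), the belt sphere of $K_N$ is an $N$-pattern near a good sphere. Proposition \ref{gap} and Lemma \ref{fill} give
\[
N-1\le b(K_N)<\infty .
\]
By Lemma \ref{invariance}, the image of each $K_N$ is related by a contactomorphism to the images of only finitely many others. So an infinite subfamily is pairwise inequivalent.

All loose embeddings in the formal class are Legendrian isotopic \cite{Mu}, so they have the same value of $b$. Hence only finitely many $K_N$ are loose, and we discard them. A Legendrian with overtwisted complement is loose \cite[Theorem 1.1 and Section 2.2]{CMP}. So the remaining spheres have tight complements. \qed

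\subsection{Remarks on the examples}

\begin{rmk}\label{open}
Closedness cannot be dropped. If $Y$ is overtwisted outside every compact set, then every Legendrian sphere in $Y$ is loose, and each formal class contains exactly one isotopy class. The theorem does hold in standard contact $\R^{2n+1}$, since spheres and their formal isotopies in $S^{2n+1}$ generically miss a point.
\end{rmk}

\begin{rmk}\label{nonsphere}
We use that the Legendrian is a sphere both in the definition of $b$ and in Lemma \ref{seed}, which depends on Dehn twists. Our methods leave the following question open.
\begin{center}
\emph{In a closed overtwisted contact manifold of dimension at least five,\\ does every formal class of every closed $n$-manifold contain a non-loose Legendrian?}
\end{center}
\end{rmk}

\part{Analytic Theory}

It remains to prove Proposition \ref{gap}. From now on $W$ is a hypertight filling of $M$, completed at both ends.

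\section{Floer homology in hypertight fillings}

\subsection{Compactness}
On the negative end $(-\infty,0]\times\pa_-W$ we use the form $e^s\alpha_-$, where $\alpha_-$ has no contractible Reeb orbits, and a fixed cylindrical almost complex structure. All Lagrangians are exact, cylindrical at the positive end, and disjoint from the negative end. The maximum principle controls holomorphic disks at the positive end as usual. The next lemma controls them at the negative end.

\begin{lem}\label{compact}
Holomorphic disks with boundary punctures, whose boundaries lie outside the negative end and whose areas are bounded, satisfy a uniform lower bound on $s$.
\end{lem}

\begin{proof}
Suppose that $\inf s\circ u_k\to-\infty$. The parts of the $u_k$ below a common regular level are compact planar curves, and by Stokes' theorem their Hofer energies are bounded. By \cite[Theorem 5.3]{AFM}, which does not require non-degeneracy, a subsequence contains annuli which converge after translation to the trivial cylinder over a closed Reeb orbit $\gamma$.

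Choose in each annulus an essential circle on which $s$ is a constant $s_k$. It bounds a disk $E_k$ in the domain. The area of $E_k$ is positive and equals $e^{s_k}\int_{\pa E_k}u_k^*\alpha_-$. So $\pa E_k$ runs along $\gamma$ in the positive direction, and $E_k$ lies below the level $s_k$ near its boundary. Any part of $E_k$ above that level would have non-positive area, by Stokes' theorem. Hence $u_k(E_k)$ lies in the negative end, and $\gamma$ is contractible in $\pa_-W$. This is a contradiction.
\end{proof}

\subsection{Floer homology}
By Lemma \ref{compact} and exactness, the usual construction of Lagrangian Floer homology applies in $W$ \cite{AS,GPS1}. We use $\Z_2$ coefficients, no grading, domain-dependent almost complex structures, and moving boundary conditions for invariance. For pairs which are disjoint at infinity we have groups $HF(L_0,L_1)$ and associative products
\[
HF(L_0,L_1)\otimes HF(L_1,L_2)\to HF(L_0,L_2).
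\]
These are invariant under isotopies which keep the Lagrangians disjoint at infinity. We recall the other standard facts that we need.

Fix a contact form on $M$, with radial coordinate $r$. Let $L$ be a connected exact filling of a connected Legendrian $\beta$ with non-degenerate short chords. After applying the Liouville flow, $L$ is cylindrical for $r\ge1$. Fix $R>1$ and let $t>0$ not be the length of a Reeb chord. Let $h(r)$ vanish for $r\le R$, be strictly convex on $(R,2R)$, and have slope $t$ for $r\ge2R$. Let $L^t$ be the image of $L$ under the time-one flow of $h$, slightly perturbed near $\{r\le R\}$ to make it transverse to $L$. Put
\[
\A(t)=HF(L^t,L).
\]

The complex $CF(L^t,L)$ has generators of action nearly $0$, which are the critical points of a Morse function on $L$. It also has one generator $\mathbf y_c$ for each Reeb chord $c$ of length less than $t$. This generator lies at the radius $r_c$ where $h'(r_c)$ is the length of $c$. Its action $r_ch'(r_c)-h(r_c)$ is positive and increases with the length.

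The differential decreases action. For $t'<t$, the Morse generators and the chords of length less than $t'$ span a subcomplex, whose inclusion induces the continuation map $\A(t')\to\A(t)$. There are products $\A(t)\otimes\A(t')\to\A(t+t')$, compatible with continuation. For $t$ smaller than all chord lengths, $\A(t)$ is the ring $H^*(L)$.

Let $\Delta$ be another Lagrangian, whose boundary misses the Reeb translates of $\beta$ for times in $[0,t]$. Then multiplication by the unit is an isomorphism $HF(L,\Delta)\to HF(L^t,\Delta)$. Using it, each $a\in\A(t)$ acts as an endomorphism of $HF(L,\Delta)$. The action is compatible with continuation and products. It is invariant under isotopies of $\Delta$ which preserve the condition on the boundary.

\section{The Floer algebra of a pattern}

In this section $\beta$ is an $N$-pattern and $L$ is a connected exact filling of it. We may change $\beta$ by a Legendrian isotopy, since appending the trace of the isotopy does not change the topology of $L$. We put $\beta$ in a normal form, construct disks on which the Floer algebra acts, and show that this action detects all short chords.

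\subsection{Test disks}
Put $m=n+1$. A \emph{chart} is an identification of part of the symplectization of $M$ with a conical subset of $\R^m\times\R^m$, with Liouville form $x\cdot dy$. A \emph{test disk} is a Lagrangian disk in a chart, cylindrical at infinity, whose part over some box in $y$-space is $\{x=x_0\}\times\text{box}$. We call this its \emph{flat part}. On the flat part, $x_0\cdot y$ is a primitive of the Liouville form.

To obtain a model, take a linking disk of the cylinder $\{y=0\}$ inside the half-space $\{x_m>0\}$. Over a small box it is the graph of a gradient, which we deform to be constant. All our test disks are images of this model under cotangent lifts of linear maps of $y$-space and dilations of $x$. We fix $R$ so large that those with flat part in $\{r\ge R\}$ lie in $\{r\ge1\}$.

Choose the contact form on $M$ to be $q\cdot dy$ on the part $|y|<1$ of the neighborhood \eqref{jet}. This gives the \emph{main chart}, with $x=rq$. Rotating and dilating one test disk, we get test disks $\Delta(x_0)$ in this chart for all $|x_0|\ge R$, which are flat over $|y|\le4\epsilon$ for some fixed small $\epsilon$.

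\subsection{Normal form}
Place $y_1,\dots,y_N$ on the $e_1$-axis, and rescale so that the pattern lies in $|y|<\epsilon/3$. The link $\bigcup\Lambda_{y_i}$ has one Reeb chord for each ordered pair $i\ne j$, lying over $q=\pm e_1$. We call these $N(N-1)$ chords the \emph{link chords}.

Fix a unit vector $q_0\perp e_1$. Since $n>1$, generic arcs for the connected sums miss the fibers over $q_0$ and $\pm e_1$. Their Lagrangian projections are embedded and disjoint, and meet that of the link only at their end points.

Along each arc there are coordinates in which the contact form is $dz-p_u\,du-p'\cdot dq'$, with $q'\in\R^{n-1}$, and $\beta$ has the generating family
\[
\tfrac13w^3-w\bigl(\rho(u)-|q'|^2\bigr).
\]
Here $\rho$ is small and positive along the arc and has a single critical point, a minimum \cite{EES,DR}. After rescaling $u$, we take $\rho=u^2+\kappa$ near $u=0$, where $\kappa>0$ is a parameter. Each connected sum adds exactly one chord, located at $u=q'=0$ and of length $\frac43\kappa^{3/2}$. We call these $N-1$ chords the \emph{neck chords}. The link chords and neck chords are shorter than $\epsilon$, and $\beta$ has no other chords of length at most $3\epsilon$.

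As $\kappa\to0$, the sphere $\beta$ converges to a union of $N$ spheres which touch at $N-1$ points. The components of the smooth part of the limit are called the \emph{sheets}. The $i$-th sheet agrees with $\Lambda_{y_i}$ away from the arcs.

Near a neck, make the Legendre transformation $q=(q_1,q')=(-p_u,q')$, $p=(u,p')$, $z'=z+uq_1$. The contact form becomes $dz'-p\cdot dq$, and $\beta$ is given by
\begin{equation}\label{neck}
(w+iu)^2=\kappa-|q'|^2+iq_1,\qquad p=(u,2wq'),\qquad z'=-\tfrac23\Re(w+iu)^3 .
\end{equation}
We record two consequences.
\begin{itemize}
\item[(a)] Near $q=0$, $\beta$ consists of two graphs. Their height difference $\frac43\Re(\kappa-|q'|^2+iq_1)^{3/2}$ has a non-degenerate maximum at $q=0$, which is the neck chord.
\item[(b)] Over a point $q=(0,q')$ with $|q'|^2>\kappa$, there are exactly two points of $\beta$. Both have $w=0$ and $z'=0$. As $\kappa\to0$ they converge to points on the two sheets joined by the neck.
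\end{itemize}

The \emph{neck chart} is given by $x=(rq,r)$ and $y=(p,z'-q\cdot p)$. Squeeze the model test disk so that it fits in this chart, lies over $|q|\le C\sigma$, and is flat over $\{|p|\le p_0,\ |y_m|\le\sigma\}$. Here $p_0$ and $C$ are fixed and $\sigma$ is small. For $\kappa<\sigma^2$, equation \eqref{neck} shows that the part of $\beta$ over $|q|\le(C+1)\sigma$ has $|p|=O(\sigma^{1/2})$ and $|y_m|=O(\sigma^{3/2})$.

Fix $\sigma$ small. Then for $t\ll\sigma$, this disk and its translates by at most $\sigma$ in $q$ meet $L$ and $L^t$ only in their flat parts. Their boundaries miss the Reeb translates of $\beta$ for times in $[0,t]$. We call them the \emph{neck disks}.

In both kinds of chart, the flow of $h(r)$ fixes $x$ and translates $y$. Put $t_1=2\kappa^{3/2}$. For small $\kappa$ this lies between the lengths of the neck chords and the lengths of the link chords. The parameter $\kappa$ is chosen last.

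\subsection{Elements of small action}
Take a small linking disk $\delta$ of the $i$-th sheet. For small $\kappa$, the group $HF(L,\delta)$ is one-dimensional, so $a\in\A(t_1)$ acts on it by a scalar $\chi_i(a)\in\Z_2$. Each sheet is connected. Moving $\delta$ along finitely many fixed paths, we see that for small $\kappa$ this scalar is the same for all the linking disks of the $i$-th sheet used below.

\begin{lem}\label{diagonal}
Let $\Delta$ be either $\Delta(2Rq_0)$, or a neck disk whose flat part lies over $q=(0,q')$ with $|q'|=\sigma$ and has $r=2R$. For small $\kappa$, the points of $L\cap\Delta$ form a basis of $HF(L,\Delta)$. Each $a\in\A(t_1)$ acts diagonally in this basis, by $\chi_i(a)$ on a point of the $i$-th sheet.
\end{lem}

\begin{proof}
The primitive on $L$ vanishes for $r\ge1$. The primitive $x_0\cdot y$ on $\Delta$ vanishes at all intersection points: in the first case because $q_0\perp y_i$, and in the second by (b). So all generators have the same action, and the differential on $CF(L,\Delta)$ is zero.

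Choose small disjoint balls around the intersection points, independent of $\kappa$. The intersections of $\Delta$ with the boundaries of these balls stay a definite distance away from $L\cup L^{t_1}$. By monotonicity there is $\hbar>0$, independent of $\kappa$, with the following property. If a holomorphic polygon has one side on $\Delta$ and the others on $L$ or $L^{t_1}$, and its area is less than $\hbar$, then its side on $\Delta$ stays in one ball.

The strips defining $CF(L^{t_1},\Delta)$ and the triangles defining the action of $\A(t_1)$ have area $O(t_1)$. For small $\kappa$ this is less than $\hbar$. So the former do not exist, and the action is diagonal. Moreover, the triangles which compute a diagonal entry are unchanged if $\Delta$ is replaced by a small linking disk which agrees with it in the relevant ball. So the entry is $\chi_i(a)$.
\end{proof}

Put $V=HF(L,\Delta(2Rq_0))$. By the lemma, $\dim V=N$. Since $\beta$ has no chords with length in $[\epsilon,3\epsilon]$, the space $\A=\A(\epsilon)$ is a unital associative algebra. We have unital homomorphisms
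\[
H^*(L)\to\A\xrightarrow{\ \pi\ }\End(V).
\]
We also write $\pi$ for the action of $\A(t_1)$ on $V$. The ideal $\widetilde H^*(L)$ is nilpotent, and by Lemma \ref{diagonal} it acts on $V$ diagonally. So it acts as zero.

\subsection{Detecting chords}

\begin{lem}\label{detect}
Let $a\in CF(L^t,L)$ be a cycle. Suppose that either $t=\epsilon$ and $a$ involves a link chord, or $t=t_1$ and $a$ involves a neck chord. Then $\pi([a])$ is not a scalar.
\end{lem}

\begin{proof}
Let $\mathbf y_c$ be a generator of maximal action among those which occur in $a$. Choose a test disk $\Delta$ whose flat part passes through the point $\mathbf y_c$. For a link chord we take $\Delta=\Delta(x_0)$ with $x_0=\pm r_ce_1$. For a neck chord we take a neck disk over $q=0$.

In the first case, $\Delta$ meets each of $L$ and $L^t$ in $N$ points, and it is isotopic to $\Delta(2Rq_0)$ through disks $\Delta(x_0)$. In the second case, it meets each of them in two points, and it is isotopic through neck disks to the one in Lemma \ref{diagonal}. In both cases the number of generators equals the dimension of the Floer homology. So the differentials on $CF(L,\Delta)$ and $CF(L^t,\Delta)$ vanish.

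The point $\mathbf y_c$ lies on all three Lagrangians. It therefore also defines generators $v\in CF(L,\Delta)$ and $v^t\in CF(L^t,\Delta)$. We compute the coefficient of $v^t$ in $a\cdot v$. The area of a triangle with inputs $\mathbf y$ and $v$ and with output $v^t$ is the action of $\mathbf y$ minus the action of $\mathbf y_c$. By the choice of $c$, this is not positive for any $\mathbf y$ which occurs in $a$. So only the constant triangle at $\mathbf y_c$ can contribute.

Near $\mathbf y_c$, the Lagrangians $L$ and $L^t$ are graphs over $x$-space, and $\Delta$ is a fiber. The branch of $L^t$ is the image of the branch of $L$ under the time-one flow of a function $G(x)$. For the link chord from $\Lambda_{y_i}$ to $\Lambda_{y_j}$ we have
\[
G=h(|x|)-(y_j-y_i)\cdot x .
\]
For a neck chord we have $G=h(r)-r\,d(q)$, where $d$ is the height difference in (a). In both cases $G$ has a non-degenerate minimum at $\mathbf y_c$. This is the configuration in which the unit acts on the Floer homology with a fiber. Its linear model is a product of $m$ triples of lines in the plane, and the constant triangle is regular and counts once. (If $\Delta$ is displaced slightly, it becomes a single small triangle.)

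Hence $[a]$ acts non-trivially on $HF(L,\Delta)$. The unit is represented by Morse generators, so the same argument applies to $[a]+1$. Therefore $[a]$ does not act on $HF(L,\Delta)$ as a scalar.

For a link chord, $HF(L,\Delta)\cong V$ as a module, and we are done. For a neck joining sheets $i$ and $j$, Lemma \ref{diagonal} gives $\chi_i([a])\ne\chi_j([a])$. By the same lemma these are two of the diagonal entries of $\pi([a])$.
\end{proof}

\subsection{Proof of Proposition \ref{gap}}
Put $k=\dim\widetilde H^*(L)$ and consider the continuation maps
\[
H^*(L)\xrightarrow{\ \iota_1\ }\A(t_1)\xrightarrow{\ \iota_2\ }\A .
\]
They are induced by inclusions of subcomplexes. The quotient complexes $Q_1$ and $Q_2$ are spanned by the neck chords and by the link chords, respectively.

By Lemma \ref{detect}, a cycle on which $\pi$ is a scalar has zero image in the relevant quotient. Applied to boundaries, this shows that $Q_1$ and $Q_2$ have zero differential. So if $d_j=\dim\ker\iota_j$, the long exact sequences give
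\[
\dim\A=(k+1)+(N-1)+N(N-1)-2(d_1+d_2).
\]
Applied to arbitrary cycles, it shows that every element of $\A(t_1)$ or $\A$ which acts on $V$ as a scalar comes from $H^*(L)$. In particular $\ker\iota_2\subset\operatorname{im}\iota_1$. Hence $d=d_1+d_2$ is the dimension of the kernel of $H^*(L)\to\A$. This kernel lies in $\widetilde H^*(L)$, so $d\le k$.

It follows that $\ker\pi$ is exactly the image of $\widetilde H^*(L)$ in $\A$. It is a nilpotent ideal of dimension $k-d$, and therefore
\[
\dim\pi(\A)=N^2-d .
\]

Now suppose that $k<N-1$. A proper unital subalgebra of the $N\times N$ matrices has codimension at least $N-1$. Indeed, by Burnside's theorem it preserves a proper non-zero subspace after passing to the algebraic closure. Since $d<N-1$, the map $\pi$ is onto and $d=0$.

Thus $I=\ker\pi$ is a nilpotent ideal of dimension $k$, and $\A/I\cong\End(V)$. If $k>0$, then $I/I^2$ is a non-zero module over $\End(V)$, so it has dimension at least $N$. This contradicts $k<N-1$. Hence $k=0$. \qed

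\end{document}
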